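\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\PGL{\operatorname{PGL}}
\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\ad{\operatorname{ad}}
\def\tr{\operatorname{tr}}
\def\End{\operatorname{End}}
\def\St{\operatorname{St}}
\def\sgn{\operatorname{sgn}}
\def\Var{\operatorname{Var}}
\def\eps{\varepsilon}

\begin{document}

\title{Joint equidistribution of newforms of level $p^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ run through holomorphic newforms of fixed weight and level $p^2$, where the prime $p$ tends to infinity. We prove that the image of the mass of $f$ under $z\mapsto(z,pz,p^2z)$ equidistributes in the cube of the modular curve of level $1$.

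For these levels, this establishes unconditionally a joint equidistribution statement proposed by Nordentoft and Toma, who treated prime levels on compact surfaces under the generalized Riemann hypothesis.

A fourth moment bound over a finite field reduces the problem to showing that two measures on the space of Hecke eigenvalues are mutually singular. They are singular unless $f$ imitates the test functions, and in that case we conclude by amplification.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of result}
The distribution of a modular form of large level can be studied by mapping its modular curve to a fixed space. Let $f$ be a holomorphic newform of weight $k$, level $q$ and trivial character. Its \emph{mass} is the probability measure $\nu_f$ on $Y_0(q)=\Gamma_0(q)\backslash\mathbb H$ proportional to $|f(z)|^2y^{k-2}\,dx\,dy$. Write $Y=Y_0(1)$, and let $\mu$ be the hyperbolic probability measure. The following theorem was conjectured by Kowalski, Michel and VanderKam \cite{KMV}. It was proved by Nelson \cite{Ne} for squarefree levels and by Nelson, Pitale and Saha \cite{NPS} in general.

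\begin{theorem}[Equidistribution in the level aspect]
If $k$ is fixed and $q\to\infty$, then the image of $\nu_f$ in $Y$ converges weakly to $\mu$.
\end{theorem}

There is a second map $Y_0(q)\to Y$, given by $z\mapsto qz$. Nordentoft and Toma \cite{NT} proposed that the two maps should become independent, in analogy with the mixing conjecture of Michel and Venkatesh \cite{MV}. Transposed to holomorphic forms of general level on the modular curve, their conjecture reads as follows.

\begin{conjecture}[Joint equidistribution in the level aspect]\label{conj}
If $k$ is fixed and $q\to\infty$, then the image of $\nu_f$ under $z\mapsto(z,qz)$ converges weakly to $\mu\otimes\mu$.
\end{conjecture}

Assuming the generalized Riemann hypothesis, they proved the corresponding statement for newforms of prime level on compact arithmetic surfaces. We prove Conjecture \ref{conj} unconditionally when $q$ is the square of a prime. There are then three natural maps to $Y$, and we show that all three become independent.

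\begin{theorem}[Joint equidistribution at level $p^2$]\label{thm:main}
Fix $k$. Let $f$ run through any sequence of newforms of weight $k$, trivial character and level $p^2$, where $p\to\infty$ is prime. Then the image of $\nu_f$ under
\[
Y_0(p^2)\to Y^3,\qquad z\mapsto(z,pz,p^2z),
\]
converges weakly to $\mu\otimes\mu\otimes\mu$.
\end{theorem}

\begin{remark}\label{rmk:critical}
Let $\phi_1,\phi_2$ be Maass eigenforms on $Y$. Expanding the integral of $\phi_1(z)\phi_2(p^2z)$ against $\nu_f$ spectrally leads to an average, over about $p^3$ forms $g$, of
\[
L(\tfrac12,f\times f\times g)^{1/2}L(\tfrac12,\phi_1\times\phi_2\times g)^{1/2}.
\]
Even the Lindel\"of hypothesis, applied term by term, bounds this only by $p^\eps$. The saving has to come from the two factors being large for different $g$.
\end{remark}

\begin{remark}
We do not settle Conjecture \ref{conj} for prime levels, where the analogue of Proposition \ref{prop:local} is false. Our argument gives no rate of convergence.
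\end{remark}

\subsection{A brief review of earlier work}
Holowinsky and Soundararajan \cite{HS} proved mass equidistribution in the weight aspect by combining a sieve bound \cite{Ho} with weak subconvexity \cite{So1}. The first is effective when $L(1,\ad f)$ is small and the second when it is not. Nelson \cite{Ne} carried their method over to the level aspect, and Hu, Nelson and Saha \cite{HNS} applied it to vectors other than newvectors. We use this method in \S\ref{sec:avg}.

Averages of products of square roots of $L$-values, as in Remark \ref{rmk:critical}, were bounded under the generalized Riemann hypothesis by Lester and Radziwi\l\l\ \cite{LR}, by Blomer and Brumley \cite{BB}, and in \cite{NT}. For toric periods, Blomer, Brumley and Radziwi\l\l\ \cite{BBR} separate the two factors using twisted first moments. The same principle underlies \S\ref{sec:main}.

\subsection{What is new in this paper}
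Three difficulties arise in applying that principle to newforms.
\begin{enumerate}
\item The twisted first moment of $L(\frac12,f\times f\times g)$ is a twisted \emph{fourth} moment of $f$. Using Deligne's theorem, we dominate it by the fourth moment of a vector-valued form, which we can evaluate asymptotically. It is essential that only an absolute constant is lost.
\item Eisenstein series contribute continuous families of test functions. The resulting problem on infinite product measures lies exactly at the critical point of multiplicative chaos; compare \cite{Kah,Ha}. We treat it by the size-biasing argument of \cite{Ly}.
\item The two factors cannot be separated if $\lambda_f(\ell)^2$ is close to $\lambda_{\phi_1}(\ell)\lambda_{\phi_2}(\ell)$ for most small primes $\ell$. However, all pairs $(\phi_1,\phi_2)$ for which this happens have the same Rankin--Selberg product. Proving the separation result at every auxiliary squarefree level then lets us remove these pairs by amplification, in the style of \cite{DFI,Ve}.
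\end{enumerate}

\subsection{Plan for the paper}
Section \ref{sec:bg} collects background. Section \ref{sec:local} proves the finite field estimate, and \S\ref{sec:avg} treats the vector-valued form; these two sections are independent. Section \ref{sec:main} combines them to isolate the possible obstruction to equidistribution, and \S\ref{sec:proof} removes it.

\subsection{Notation and conventions}
The letter $\ell$ denotes a prime, $\theta=7/64$, and $\mu$ denotes the hyperbolic probability measure on any $Y_0(n)$. Limits are taken along the sequence of forms $f$, so $p$ may be assumed larger than any fixed integer. Implied constants may depend on $k$, on $\eps$ and on fixed test data, unless they are called absolute. Endomorphisms carry the Hilbert--Schmidt norm.

\subsection{Passage to a subsequence}
It suffices to show that every sequence in Theorem \ref{thm:main} has a subsequence for which the conclusion holds. By Deligne's bound, we may therefore assume from now on that the normalized Hecke eigenvalues converge:
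\[
\lambda_f(\ell)\to\lambda(\ell)\in[-2,2]\qquad\text{for every fixed prime }\ell.
\]
Nothing is assumed about the limit $\lambda$.

\section{Background on automorphic forms}\label{sec:bg}

\subsection{Hecke operators and spectral measures}
Let $G=\PGL_2$, $K_\ell=G(\mathbb Z_\ell)$ and $X=G(\mathbb Q)\backslash G(\mathbb A)$, with its invariant probability measure. The group $G(\mathbb A)$ acts on functions by right translation. Let $a_n\in G(\mathbb A)$ have component $\operatorname{diag}(1,\ell^j)$ at $\ell$ whenever $\ell^j\,\|\,n$, and be trivial elsewhere. We regard functions on $Y_0(m)$ as functions on $X$. Then $a_n$ acts on them by $z\mapsto nz$.

On the $K_\ell$-fixed vectors of a unitary representation, define the self-adjoint operator
\[
T_\ell=(\ell^{1/2}+\ell^{-1/2})\int_{K_\ell}\kappa\,a_\ell\,d\kappa .
\]
If $u$ is a unit joint eigenvector with eigenvalues $\xi(\ell)$, then $s_\xi(n):=\langle a_nu,u\rangle$ is real, multiplicative, and depends only on $\xi$. We have
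\begin{equation}\label{eq:sph}
s_\xi(\ell)=\frac{\ell^{1/2}\xi(\ell)}{\ell+1},\qquad
s_\xi(\ell^2)=\frac{\ell\,\xi(\ell)^2-\ell-1}{\ell(\ell+1)}.
\end{equation}
By Kim--Sarnak \cite{KS}, the spectrum of $L^2(X)$ outside the one-dimensional representations satisfies
\begin{equation}\label{eq:KS}
|\xi(\ell)|\le2\ell^\theta,\qquad s_\xi(\ell^j)\ll(j+1)\ell^{-j(1/2-\theta)}.
\end{equation}

Suppose that $u$ is fixed by $K_\ell$ for all $\ell\nmid r$. Its \emph{spectral measure} $m_u$ lives on the compact space $\prod_{\ell\nmid r}[-\ell^{1/2}-\ell^{-1/2},\ell^{1/2}+\ell^{-1/2}]$. It satisfies $\|Au\|^2=\int|A|^2\,dm_u$ for each polynomial $A$ in finitely many $T_\ell$. By the Cartan decomposition, $\|Au\|^2$ is a finite linear combination of the numbers $\langle a_nu,u\rangle$ with $(n,r)=1$, with coefficients depending only on $A$.

For a function $\phi$ on a fixed curve $Y_0(n)$, put $\phi^\pm=a_p^{\pm1}\phi$. If $\phi_1,\phi_2$ are bounded, then
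\begin{equation}\label{eq:mix}
\int_{K_p}\kappa(\phi_1^-\phi_2^+)\,d\kappa\to\mu(\phi_1)\mu(\phi_2)\quad\text{in }L^1(X).
\end{equation}
Indeed, the left side is an average over pairs of distinct $p$-neighbours. It differs by $O(1/p)$ from the product of the averages of $\phi_1$ and $\phi_2$ over all $p$-neighbours, and \eqref{eq:KS} applies to these.

\subsection{Newforms of level $p^2$}\label{sec:new}
Put $L_f=L(1,\ad f)$ and $w(y)=y^{k/2}e^{-2\pi y}$. Let
\[
f^*(z)=c_f\sum_{m\ge1}\frac{\lambda_f(m)}{\sqrt m}\,w(my)e^{2\pi imx}
\]
be the positive multiple of $y^{k/2}f(z)$ with $\mu(|f^*|^2)=1$. Rankin--Selberg theory gives $c_f^2\asymp1/L_f$, and $L_f\gg p^{-\eps}$ by \cite{HL}. We have $\lambda_f(m)=0$ when $p\mid m$.

Let $\pi$ be the automorphic representation of $f$, and let $\varphi\in\pi$ be the unit vector corresponding to $f^*(z/p)$. Then, for functions $\psi,\phi_1,\phi_2$ on $Y$,
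\begin{equation}\label{eq:weyl}
\int\phi_1(z)\psi(pz)\phi_2(p^2z)\,d\nu_f=\int_X|\varphi|^2\,\psi\,\phi_1^-\phi_2^+ .
\end{equation}

Let $H=\PGL_2(\mathbb F_p)$, with diagonal torus $D$ and upper unipotent subgroup $N$, and let $\eta$ be the quadratic character of $\mathbb F_p^\times$. The group $K_p$ acts through $H$ on the space $V$ spanned by the $K_p$-translates of $\varphi$, and $V^D=\mathbb C\varphi$. The component $\pi_p$ is a supercuspidal representation of depth zero, a tamely ramified principal series, or a ramified quadratic twist of the Steinberg representation. Accordingly $V$ is a cuspidal representation of $H$, an irreducible principal series, or $\St\otimes\eta$. In particular, $V$ is irreducible and
\[
d:=\dim V\in\{p-1,p,p+1\}.
\]
Each nontrivial character of $N$ occurs once in $V$, and $\dim V^N\le2$.

Define $F:X\to V$ by requiring that $u(x)=\sqrt d\,\langle u,F(x)\rangle$ for all $u\in V$. Then $F(x\kappa)=\kappa^{-1}F(x)$ for $\kappa\in K_p$. For fixed $n$ and any orthonormal basis $(u_i)$ of $V$, put
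\begin{equation}\label{eq:bn}
b_n(x)=\langle F(x),F(xa_n)\rangle=\frac1d\sum_iu_i(xa_n)\overline{u_i(x)}.
\end{equation}
This is a function on $Y_0(n)$, and
\begin{equation}\label{eq:bn2}
|b_n|\le\tfrac12(b_1+a_nb_1),\qquad \mu(b_n)=s_{\lambda_f}(n)\to s_\lambda(n).
\end{equation}

\subsection{Rankin--Selberg products}
Let $\tau$ be a fixed cuspidal representation of $G(\mathbb A)$, with Hecke eigenvalues $\lambda_\tau$. The prime number theorem for $L(s,\tau\times\tau)$ gives (see \cite{LWY})
\begin{equation}\label{eq:pnt}
\sum_{\ell\le x}\lambda_\tau(\ell)^2\log\ell\ll x,\qquad
\sum_{\ell\le x}\frac{\lambda_\tau(\ell)^2}{\ell}=\log\log x+O(1).
\end{equation}
Ramakrishnan \cite[Theorem M]{Ra} attaches to two such representations an isobaric representation $\Pi=\tau_1\boxtimes\tau_2$ of $\GL_4(\mathbb A)$, whose local $L$- and $\eps$-factors are those of $\tau_1\times\tau_2$. At unramified primes we have $\lambda_\Pi=\lambda_{\tau_1}\lambda_{\tau_2}$, and the Satake parameters are at most $\ell^{2\theta}$ in absolute value.

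Since $2\theta<1/4$, higher prime powers contribute $O(1)$ to $\log L(\sigma,\Pi\times\Pi')$ for any two such products and $\sigma>1$. Rankin--Selberg $L$-functions of cuspidal representations have a simple pole at $1$ for dual pairs, and are otherwise finite and nonzero there. Hence
\begin{gather}
\sum_\ell\lambda_\Pi(\ell)^2\ell^{-\sigma}=m\log\frac1{\sigma-1}+O(1)\quad(1<\sigma\le2)\quad\text{for some integer }m\ge1,\label{eq:rs1}\\
\sum_\ell\frac{(\lambda_\Pi(\ell)-\lambda_{\Pi'}(\ell))^2}{\ell}<\infty\quad\Longrightarrow\quad\Pi\cong\Pi'.\label{eq:rs2}
\end{gather}

\section{A fourth moment bound over a finite field}\label{sec:local}

\begin{proposition}\label{prop:local}
There is an absolute constant $C$ such that every $B\in\End(V)$ satisfies
\[
\frac1{|H|}\sum_{h\in H}\bigl|d\,\langle Bh\varphi,h\varphi\rangle-\tr B\bigr|^2\le C^2\|B\|^2 .
\]
\end{proposition}

Implied constants in this section are absolute. Let $\mathcal T$ be either $\mathbb F_p^\times$ or the group of elements of norm one in $\mathbb F_{p^2}$, and let $\eta_{\mathcal T}$ be its quadratic character. For a character $\chi$ of $\mathcal T$ and $t\in\mathbb F_p\setminus\{\pm2\}$, put
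\[
S_\chi(t)=\sum_{z\in\mathcal T}\chi\eta_{\mathcal T}(z)\,\eta(z+z^{-1}-t).
\]
These are the Legendre and Soto-Andrade sums; see \cite{Ka2}.

\begin{lemma}\label{lem:deligne}
Let $\chi,\chi'$ be nontrivial characters, each of either group. Then
\[
|S_\chi(t)|\le2\sqrt p,\qquad\Bigl|\sum_{t\ne\pm2}S_\chi(t)^2S_{\chi'}(t)\Bigr|\le8p^2.
\]
\end{lemma}

\begin{proof}
The summand of $S_\chi(t)$ is the trace function of a rank one sheaf on a torus. Over $\overline{\mathbb F}_p$ this sheaf is $\mathcal L_\chi(z)\otimes\mathcal L_\eta(z^2-tz+1)$, where $\mathcal L_\chi$ is a nontrivial Kummer sheaf. It is tame, and is ramified at exactly four points of $\mathbb P^1$. By \cite{De}, its first compactly supported cohomology forms a lisse sheaf $\mathcal F_\chi$ on $U=\mathbb P^1\setminus\{\pm2,\infty\}$, of rank $2$ and pure of weight $1$, with trace function $-S_\chi$. This gives the first bound.

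Substitute $t=v+v^{-1}$ and replace $z$ by $vz$. The quadratic becomes $(1-z)(1-v^2z)$. Thus the pullback of $\mathcal F_\chi$ is geometrically a Kummer twist of the pullback under $v\mapsto v^2$ of the hypergeometric sheaf with characters $(1,\bar\chi\eta;\ \eta,\bar\chi)$. The two pairs of characters are disjoint and have the same product. By \cite[Theorem 8.4.2]{Ka}, this hypergeometric sheaf is tame and geometrically irreducible, and its monodromy at $1$ is a pseudoreflection of determinant one. An irreducible algebraic subgroup of $\GL_2$ with a nontrivial unipotent element contains $\SL_2$. Therefore $\mathcal F_\chi$ is tame and its geometric monodromy group contains $\SL_2$.

The geometric constituents of $\mathcal F_\chi^{\otimes2}$ thus have ranks $1$ and $3$, while $\mathcal F_{\chi'}$ is irreducible of rank $2$. So $H^2_c$ vanishes for $\mathcal F_\chi^{\otimes2}\otimes\mathcal F_{\chi'}$. This sheaf is tame of rank $8$ and weight $3$, and $U$ has Euler characteristic $-1$. Hence $H^1_c$ has dimension $8$ and, by \cite{De}, weights at most $4$.
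\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
We may assume that $\tr B=0$. Let $Q$ be the orthogonal projection onto $\mathbb C\varphi$, so that $\langle Bh\varphi,h\varphi\rangle=\langle B,hQh^{-1}\rangle$. For an irreducible representation $W$ of $H$, let $Q_W$ be the $W$-isotypic component of $Q$. By Schur orthogonality, the Hermitian form to be bounded respects the isotypic decomposition of $\End(V)$, and its norm on the $W$-component is at most
\[
e(W):=\frac{d^2\|Q_W\|^2}{\dim W}=\frac{d^2}{|H|}\sum_{h\in H}\omega_W(h)\,\omega_V(h)^2,
\qquad\omega_W(h):=\frac1{p-1}\sum_{g\in D}\tr_W(hg).
\]
Here we used that the characters of $H$ are real and that $\omega_V(h)=\langle h\varphi,\varphi\rangle$. We must show that $e(W)\ll1$ for nontrivial $W$. Note that $d^2/|H|\asymp1/p$ and $|\omega_W|\le\dim W^D\le2$.

The normalizer of $D$ has $O(p)$ elements and contributes $O(1)$. The remaining $O(p^2)$ elements with a zero entry lie in the double coset, under this normalizer, of any $n\in N\setminus\{1\}$. Since $ng$ is conjugate to $g$ for $1\ne g\in D$, we have
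\[
(p-1)\omega_V(n)=(p-1)-d+\tr_V(n)=O(1).
\]
The function $\omega_V^2$ is bi-invariant under the normalizer, so these elements contribute $O(1/p)$.

Now let $h=(h_{ij})$ have no zero entry. Put $x=h_{11}h_{22}/\det h\notin\{0,1\}$; each such value arises from $(p-1)^2$ elements. Write $s(z)=z+2+z^{-1}$. As $g$ runs over $D$, the invariant $\tr(hg)^2/\det(hg)$ runs over the values $xs(y)$ with $y\in\mathbb F_p^\times$. It takes a given value $c$ exactly $1+\eta(c(c-4x))$ times.

The principal series and cuspidal representations of $H$ are attached to the characters $\chi$ of the two groups $\mathcal T$. At an element $g\ne1$ of nonzero trace, their characters equal
\[
\pm\sum_{z\in\mathcal T:\ s(z)=\tr(g)^2/\det g}\chi(z),
\]
and at elements of trace zero they are $O(1)$. Also $\eta(s(z))=\eta_{\mathcal T}(z)$ for $z\ne-1$. For $\chi\neq1$ we obtain
\begin{equation}\label{eq:omega}
(p-1)\omega_W(h)=\pm S_\chi(4x-2)+O(1),
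\end{equation}
with a sign independent of $h$. Since $\omega_{\eta\circ\det}=0$, this formula also covers $W=\St\otimes\eta$, with $\chi=\eta$. In particular it covers $V$. For $W=\St$, the same computation with $\chi=1$, after subtracting the trivial representation, gives
\[
(p-1)\omega_{\St}(h)=\sum_{z\in\mathbb F_p^\times}\eta\bigl(z^2-(4x-2)z+1\bigr)+O(1)=O(1).
\]
In every case, Lemma \ref{lem:deligne} gives $\sum_x\omega_W\omega_V^2\ll p^2/p^3$. These elements therefore contribute $O(p^{-1}\cdot p^2\cdot p^{-1})=O(1)$ to $e(W)$.
\end{proof}

\section{Equidistribution for the vector-valued form}\label{sec:avg}

\begin{proposition}\label{prop:avg}
The measures $b_1\mu$ on $Y$ are tight. For each fixed $n$, the functions $b_n$ converge locally uniformly on $Y_0(n)$ to the constant $s_\lambda(n)$.
\end{proposition}

The proof adapts the arguments of \cite{HS} and \cite{Ne}. We first make some reductions.

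Up to conjugation and a factor $y^{k/2}$, both $F$ and $a_nF$ define holomorphic functions on $\mathbb H$ with values in a Hilbert space, and both have $L^2(X)$-norm $1$. So the $b_n$ are locally bounded and equicontinuous. It suffices to prove tightness and to show that every locally uniform limit of the $b_n$ equals $s_\lambda(n)$.

Since $\lambda_f(pm)=0$, the vector $\varphi$ is orthogonal to $V^N$. Its components in the other $p-1$ eigenspaces of $N$ are permuted by $D$, so they have equal norm. Take a basis of $N$-eigenvectors in \eqref{eq:bn}. This gives
\begin{equation}\label{eq:fourier}
b_n(z)=\frac{p-1}{dp}\sum_{j\bmod p}f^*\Bigl(n\frac{z+j}p\Bigr)\overline{f^*\Bigl(\frac{z+j}p\Bigr)}+R(z).
\end{equation}
The term $R$ is the contribution of $V^N$. It is $O(1/p)$ times a sum of at most two products of automorphic forms of norm one and level dividing $np$. Since that level grows, we check separately that $R$ is negligible near the cusp $\infty$.

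\begin{lemma}\label{lem:twist}
Proposition \ref{prop:avg} holds along any subsequence on which $f$ is a twist of a form of level $1$. For the remaining $f$, the term $R$ tends to $0$ locally uniformly on $\mathbb H$, and for $n=1$ its integral over $\{0\le x\le1,\ y\ge1\}$ tends to $0$.
\end{lemma}

\begin{proof}
In the first case, the unit form $u$ of level $1$ ranges over a finite set. Its $p+1$ Hecke translates at $p$ have equal pairwise inner products of size $O(1/p)$, and their sum has norm $O(\sqrt p)$. Up to the twist, $V$ consists of their linear combinations with coefficients of sum zero. So $b_n$ differs by $O(1/p)$ in $L^1$ from the average of $\pm a_nu\cdot\bar u$ over $p$-neighbours. By \eqref{eq:KS}, $b_n-\mu(b_n)\to0$ in $L^1$, which suffices.

Otherwise $V^N$ is zero, or has an orthonormal basis of twists of newforms of level $p$. Their normalized Fourier coefficients are $\ll(pm)^\eps$, by Deligne's bound and the lower bound for $L_f$. Such forms are $O(p^\eps)$ on compact subsets of $\mathbb H$, and are $O(p^\eps e^{-y})$ for $y\ge1$. This proves the second claim.
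\end{proof}

For the rest of this section, we exclude twists of forms of level $1$.

\begin{lemma}[No escape of mass]\label{lem:tight}
The measures $b_1\mu$ are tight.
\end{lemma}

\begin{proof}
For $Z\ge1$, \eqref{eq:fourier} and Parseval's identity show that the mass of $\{y>Z\}$ is
\[
\frac3\pi\cdot\frac{p-1}d\cdot\frac{c_f^2}p\int_0^{\sqrt p}w(v)^2\sum_{m\le pv/Z}\lambda_f(m)^2\,\frac{dv}{v^2}+o(1).
\]
Soundararajan \cite{So2} proved that any function $g$ satisfying the Hecke relations of level $1$ obeys
\[
\sum_{m\le x/Z}|g(m)|^2\ll\frac{1+\log Z}{\sqrt Z}\sum_{m\le x}|g(m)|^2,
\]
with an absolute constant. For $m<p^2$, the function $\lambda_f$ agrees with such a $g$. Comparing with $Z=1$, we find that the mass is $O(Z^{-1/2}\log2Z)+o(1)$.
\end{proof}

\begin{lemma}[Small adjoint value]\label{lem:small}
Proposition \ref{prop:avg} holds along any subsequence on which $f$ is not dihedral and $L_f\le(\log p)^{-2/5}$.
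\end{lemma}

\begin{proof}
Let $\sigma_0$ be the divisor function. Holowinsky \cite{Ho} proved that for multiplicative $g$ with $0\le g\le\sigma_0$, and $0<|l|\le x$,
\begin{equation}\label{eq:sieve}
\sum_{m\le x,\ m+l\ge1}g(m)g(m+l)\ll\frac{\sigma_0(|l|)\,x}{(\log ex)^{2-\eps}}\prod_{\ell\le x}\Bigl(1+\frac{2g(\ell)}\ell\Bigr).
\end{equation}
Take $g=\sigma_0$ on powers of primes dividing $n$, and $g=|\lambda_f|$ on other prime powers. Then $|\lambda_f(m)|\le\min(g(m),g(nm))$.

Fix $y>0$ and an integer $h\ne0$. Since $w(v)\ll\sqrt v\,e^{-v}$, the $h$th Fourier coefficient at height $y$ of the main term in \eqref{eq:fourier} is
\[
\ll\frac1{pL_f}\sum_mg(m)g(m+hp)e^{-my/p}
\ll\frac{(\log p)^{-2+\eps}}{L_f}\prod_{\ell\le p}\Bigl(1+\frac{2|\lambda_f(\ell)|}\ell\Bigr).
\]
For nondihedral $f$, the right side is $\ll(\log p)^{1/6+2\eps}L_f^{1/2}$. This is \cite[Lemma 3]{HS}, in the level aspect form of \cite[Lemma 5.1]{Ne} and \cite{NPS}. By hypothesis, this bound tends to $0$.

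Thus any limit of the $b_n$ is invariant under all horizontal translations. It is also $\Gamma_0(n)$-invariant, hence $\SL_2(\mathbb R)$-invariant, hence constant. By Lemma \ref{lem:tight} and \eqref{eq:bn2}, the constant is $s_\lambda(n)$.
\end{proof}

\begin{lemma}[Large adjoint value]\label{lem:large}
Proposition \ref{prop:avg} holds along any subsequence on which $f$ is dihedral or $L_f>(\log p)^{-2/5}$.
\end{lemma}

\begin{proof}
Cusp forms and incomplete Eisenstein series span a space whose uniform closure contains $C_c(Y_0(n))$. It therefore suffices to show that $\mu(b_n\Psi)-\mu(b_n)\mu(\Psi)\to0$ for each fixed $\Psi$ of either kind.

Let $\Psi$ be a factorizable vector in a cuspidal representation $\tau$. Apply Ichino's formula \cite{Ic} to the vector $d^{-1}\sum_ia_nu_i\otimes\bar u_i\otimes\Psi$. It gives
\[
|\mu(b_n\Psi)|^2\ll\frac{|L(\frac12,\pi\times\pi\times\tau)|}{L_f^2}\prod_{v\mid np\infty}|I_v|,
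\]
where $I_v$ is the integral over $G(\mathbb Q_v)$ of the local matrix coefficient of that vector, and each $K_\ell$ has volume $1$. For $v\mid n\infty$ we have $I_v\ll1$, by the temperedness of $\pi_v$ and the Kim--Sarnak bound for $\tau_v$. At $p$ we have
\[
I_p=\frac1{d^2}\sum_{j\ge0}\operatorname{vol}(K_pa_p^jK_p)\,\|Pa_p^jP\|^2\,s_{\lambda_\tau}(p^j),
\]
where $P$ is the projection of $\pi_p$ onto $V$. The term $j=0$ equals $1/d$.

Having excluded twists of unramified representations, we know that $V$ is the full space of vectors in $\pi_p$ fixed by the kernel of $K_p\to H$. For $j\ge1$, the element $a_p^j$ determines a path of length $j$ in the tree of $G(\mathbb Q_p)$. The product of $P$ and $a_p^jPa_p^{-j}$ equals the product of the projections onto the vectors fixed by the pro-$p$ Iwahori subgroups of the first and last edges of this path.

These spaces of fixed vectors are identified with the Jacquet module of $\pi_p$. It has dimension at most $2$ and is multiplicity free under the diagonal units. Translation along the path therefore acts on it diagonally, with eigenvalues of modulus at most $p^{-1/2}$ per step, by temperedness. Hence $\|Pa_p^jP\|^2\le2p^{1-j}$, and \eqref{eq:KS} gives $I_p\ll1/p$. We conclude that
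\begin{equation}\label{eq:cusp}
\mu(b_n\Psi)\ll p^{-1/2}L_f^{-1}\,|L(\tfrac12,\pi\times\pi\times\tau)|^{1/2}.
\end{equation}

If $\Psi$ is an incomplete Eisenstein series, then $\Psi-\mu(\Psi)$ is an integral over $t\in\mathbb R$, with rapidly decaying weights, of unitary Eisenstein series $E_{\chi,t}$ attached to finitely many Dirichlet characters $\chi$. Unfold $\mu(b_nE_{\chi,t})$. The local integrals at $v\mid n\infty$ are $O(1)$ by temperedness. The local integral at $p$ is bounded by
\[
\frac1d\sum_i\int_{\mathbb Q_p^\times}|W_i(y)|^2|y|^{-1/2}\,d^\times y,
\]
where the $W_i$ are the Kirillov functions of an orthonormal basis of $N$-eigenvectors. Of these, $p-1$ are supported on $|y|=p$. The others are $O(|y|^{1/2})$ and are supported on $|y|\le1$. So the local integral is $O(p^{-1/2})$, and
\begin{equation}\label{eq:eis}
\mu(b_nE_{\chi,t})\ll(1+|t|)^{O(1)}p^{-1/2}L_f^{-1}\,|L(\tfrac12+it,\ad\pi\times\chi)|.
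\end{equation}

For each local type in \S\ref{sec:new}, the conductor of $\ad\pi$ divides $p^2$. Soundararajan's weak subconvexity theorem \cite{So1} bounds the $L$-values in \eqref{eq:cusp} and \eqref{eq:eis} by $\mathcal C^{1/4}(\log\mathcal C)^{-1+\eps}$, where $\mathcal C$ is the analytic conductor. Its weak Ramanujan hypothesis follows from Deligne's bound and Rankin--Selberg theory for $\tau$, as in \cite[Examples 1, 2]{So1} and \cite[\S5]{Ne}. The quantity to be estimated is thus $O((\log p)^{-1/2+\eps}/L_f)$. This tends to $0$ if $L_f>(\log p)^{-2/5}$.

If $f$ is dihedral, then $\ad\pi$ contains the quadratic character of conductor $p$. Bound the corresponding factor by Burgess's theorem in \eqref{eq:eis}, and by subconvexity for character twists of $\tau$ \cite{BH} in \eqref{eq:cusp}. Bound the other factors by convexity. This saves a power of $p$, which suffices because $L_f\gg p^{-\eps}$.
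\end{proof}

Lemmas \ref{lem:twist}--\ref{lem:large} together prove Proposition \ref{prop:avg}.

\section{Main estimates}\label{sec:main}
For squarefree $r$, push forward the complex measure $a_r\varphi\cdot\bar\varphi\,dx$ to $Y_0(r)^3$ under $x\mapsto(x,xa_p^{-1},xa_p)$. These measures have total variation at most $1$. After passing to a subsequence, we may assume that they converge vaguely, for every $r$, to a measure $J_r$. By \eqref{eq:weyl}, our goal is to show that $J_1=\mu^{\otimes3}$.

For $\psi\in C_c(Y_0(r))$ and $\Phi\in C_c(Y_0(r))\otimes C_c(Y_0(r))$, put
\[
\Delta_r(\psi,\Phi)=J_r(\psi\otimes\Phi)-s_\lambda(r)\,\mu(\psi)\,\mu^{\otimes2}(\Phi).
\]

\begin{definition}
A pair $(\tau_1,\tau_2)$ of cuspidal representations is \emph{exceptional} if
\[
\sum_\ell\frac{\bigl(\lambda_{\tau_1}(\ell)\lambda_{\tau_2}(\ell)-\lambda(\ell)^2\bigr)^2}\ell<\infty .
\]
\end{definition}

\begin{theorem}\label{thm:sep}
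The form $\Delta_r$ extends to $L^2(Y_0(r))\times L^2(Y_0(r)^2)$, with norm at most the absolute constant $C$. We have $\Delta_r(\psi,\Phi)=0$ in each of the following cases:
\begin{enumerate}
\item $\mu(\psi)=0$;
\item $\Phi$ is orthogonal to $\tau_1\otimes\tau_2$ for every exceptional pair $(\tau_1,\tau_2)$.
\end{enumerate}
\end{theorem}

\subsection{Reduction to spectral measures}
Let $e$ be a unit spherical vector in the tempered representation of the finite adelic group with Hecke eigenvalues $\lambda$. Let $\mathbb P_\psi$ and $\mathbb Q_\Phi$ be the spectral measures of $e\otimes e\otimes\psi$ and of $\Phi\in L^2(X\times X)$, both taken for the \emph{diagonal} action of the groups $G(\mathbb Q_\ell)$ with $\ell\nmid r$.

\begin{lemma}\label{lem:reduce}
The form $\Delta_r$ extends as claimed. It vanishes at $(\psi,\Phi)$ whenever $\mathbb P_\psi$ and $\mathbb Q_\Phi$ are mutually singular.
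\end{lemma}

\begin{proof}
Let $\psi$ and $\Phi$ be compactly supported as above. Put
\[
\delta=a_r\varphi\cdot\bar\varphi-b_r,\qquad\Phi_p(x)=\Phi(xa_p^{-1},xa_p).
\]
Since $b_r\psi$ is $K_p$-invariant, Proposition \ref{prop:avg} and \eqref{eq:mix} give $\Delta_r(\psi,\Phi)=\lim\int_X\psi\,\delta\,\Phi_p$.

Define $B(x)\in\End(V)$ by $B(x)u=\langle u,F(xa_r)\rangle F(x)$. Then
\[
\delta(x)=d\,\langle B(x)\varphi,\varphi\rangle-\tr B(x),\qquad B(x\kappa)=\kappa^{-1}B(x)\kappa\quad(\kappa\in K_p).
\]
Let $A$ be a fixed real polynomial in the $T_\ell$ with $\ell\nmid r$. It commutes with $K_p$. Applying Proposition \ref{prop:local} to the values of $A(\psi B)$ and integrating over $X$, we get
\[
\|A(\psi\delta)\|\le C\|A(\psi B)\|.
\]
For $(n,r)=1$, Proposition \ref{prop:avg} gives
\[
\langle a_n(\psi B),\psi B\rangle=\int_Xa_n\psi\cdot\bar\psi\cdot\overline{b_n}\cdot a_rb_n\ \to\ s_\lambda(n)^2\langle a_n\psi,\psi\rangle .
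\]
Hence $\|A(\psi B)\|\to\|A\|_{L^2(\mathbb P_\psi)}$. Likewise \eqref{eq:mix}, applied at level $nr$, gives $\langle a_n\Phi_p,\Phi_p\rangle\to\langle a_n\Phi,\Phi\rangle$. Hence $\|A\Phi_p\|\to\|A\|_{L^2(\mathbb Q_\Phi)}$.

Now write
\[
\int\psi\delta\,\Phi_p=\int A(\psi\delta)\,\Phi_p+\int\psi\delta\cdot(1-A)\Phi_p .
\]
The Cauchy--Schwarz inequality yields
\[
|\Delta_r(\psi,\Phi)|\le C\|A\|_{L^2(\mathbb P_\psi)}\|\Phi\|+C\|\psi\|\,\|1-A\|_{L^2(\mathbb Q_\Phi)} .
\]
The case $A=1$ gives the extension, and the inequality persists by continuity. If the two measures are mutually singular, choose a $\mathbb P_\psi$-null set that carries $\mathbb Q_\Phi$. Letting $A$ tend to its indicator function in $L^2(\mathbb P_\psi+\mathbb Q_\Phi)$ finishes the proof.
\end{proof}

\subsection{Product measures}
\begin{definition}
A product probability measure on $\prod_{\ell\nmid r}[-2,2]$ has \emph{bias} $\beta$ if its coordinates $\omega_\ell$ satisfy
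\[
\mathbb E\,\omega_\ell=\beta(\ell)\ell^{-1/2}+O(\ell^{-3/4}),\qquad\Var\omega_\ell=1+O(\ell^{-1/4}).
\]
\end{definition}

\begin{lemma}\label{lem:bias}
Let $v_1,v_2,v_3$ be unit spherical eigenvectors whose eigenvalues $\xi_1,\xi_2,\xi_3$ satisfy \eqref{eq:KS}.
\begin{enumerate}
\item The spectral measure of $v_1\otimes v_2$ is a product measure with bias $\xi_1\xi_2$.
\item If $\xi_1,\xi_2$ are bounded, then that of $v_1\otimes v_2\otimes v_3$ is a product measure with bias $0$.
\end{enumerate}
In both cases the factors are absolutely continuous.
\end{lemma}

\begin{proof}
The matrix coefficient $\prod_is_{\xi_i}(n)$ is multiplicative, so the measure is a product. By \eqref{eq:KS}, each local matrix coefficient is square-integrable. Each factor is therefore absolutely continuous with respect to Plancherel measure on $[-2,2]$. The mean and variance follow from \eqref{eq:sph}, \eqref{eq:KS} and the identities $\mathbb E\,s_\omega(\ell^j)=\prod_is_{\xi_i}(\ell^j)$ for $j=1,2$.
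\end{proof}

Because $r$ is squarefree, the continuous spectrum of $Y_0(r)$ has Hecke eigenvalues $2\cos(t\log\ell)$, and it is absolutely continuous in $t$. We must therefore consider three families of biases $\beta_t(\ell)$, indexed by $t\in\mathbb R^m$ with $m=0,1,2$ respectively:
\begin{equation}\label{eq:families}
\lambda_{\tau_1}(\ell)\lambda_{\tau_2}(\ell),\qquad
2\lambda_\tau(\ell)\cos(t\log\ell),\qquad
4\cos(t_1\log\ell)\cos(t_2\log\ell).
\end{equation}
The case $m=0$ of the next lemma is a form of Kakutani's criterion \cite{Kak}.

\begin{lemma}\label{lem:sing}
Let $b$ be a bounded real function on the primes, and let $\beta_t$ be one of the families \eqref{eq:families}. If $m=0$, assume that $\sum_\ell(\beta(\ell)-b(\ell))^2/\ell=\infty$. Then there is a Borel set $\Sigma$ with the following two properties.
\begin{enumerate}
\item Every measure of bias $b$ gives $\Sigma$ measure $0$.
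\item For almost all $t$, every measure of bias $\beta_t$ gives $\Sigma$ measure $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\gamma_t=\beta_t-b$ and $c(\ell)=1+\sup_t|\beta_t(\ell)|$. Then $c(\ell)\ll\ell^{1/4}$, and $\sum c(\ell)^2\ell^{-5/4}<\infty$ by \eqref{eq:pnt} and \eqref{eq:rs1}. Define
\[
Z_P(t)=\sum_{\ell\le P}\Bigl(\frac{\gamma_t(\ell)}{\sqrt\ell}\Bigl(\omega_\ell-\frac{b(\ell)}{\sqrt\ell}\Bigr)-\frac{\gamma_t(\ell)^2}{2\ell}\Bigr),
\qquad M_P=\int_{\mathbb R^m}e^{Z_P(t)-|t|^2}\,dt,
\]
where there is no integration if $m=0$. Let $\Sigma$ be the event $\sup_PM_P=\infty$. Changing finitely many coordinates changes $M_P$ by a bounded factor, so $\Sigma$ is a tail event.

Consider first a measure of bias $b$. By Taylor expansion, the exponential of the $\ell$th term of $Z_P(t)$ has expectation $\exp(O(c(\ell)^2\ell^{-5/4}))$, uniformly in $t$. Dividing each such exponential by its expectation turns $M_P$ into a nonnegative martingale, and changes it only by a bounded factor. A nonnegative martingale is almost surely bounded. This proves (1).

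For (2), put $V_P(t)=\sum_{\ell\le P}\gamma_t(\ell)^2/\ell$. We claim that for almost all $t$ there is a sequence $P\to\infty$ along which
\begin{equation}\label{eq:crit}
V_P(t)\to\infty,\qquad V_P(t)\ge2m\log\log P-O_t(1).
\end{equation}
For $m=0$ this is the hypothesis. For $m\ge1$, expanding the square and using \eqref{eq:pnt} gives
\[
V_P(t)=2m\log\log P+\sum_{\ell\le P}\frac{b(\ell)^2}\ell+R_P(t)+O(1).
\]
Here $R_P(t)$ is a sum of boundedly many expressions $\sum_{\ell\le P}\alpha(\ell)\cos(\Lambda(t)\log\ell)/\ell$, where $\Lambda$ is a nonzero linear form and $\alpha(\ell)\ll c(\ell)^2$. The Fourier transform of the Gaussian decays rapidly, so \eqref{eq:pnt} gives
\[
\int R_P(t)^2e^{-|t|^2}\,dt\ll\sum_{j\ge0}\Bigl(\sum_{e^j<\ell\le e^{j+1}}\frac{c(\ell)^2}\ell\Bigr)^2\ll\sum_{j\ge0}\frac1{(j+1)^2}\ll1 .
\]
By Fatou's lemma, $\liminf_P|R_P(t)|<\infty$ for almost all $t$. This proves the claim.

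Fix such a $t$ and a measure of bias $\beta_t$. Let $I$ be the cube of side $1/\log P$ centred at $t$, and let $\overline Z_P$ be the average of $Z_P$ over $I$. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\log M_P\ge\overline Z_P-m\log\log P-O_t(1).
\end{equation}
If $m\ge1$ and $t'\in I$, then $\gamma_{t'}(\ell)-\gamma_t(\ell)\ll c(\ell)\log\ell/\log P$. So in all cases $\sum_{\ell\le P}(\gamma_{t'}-\gamma_t)^2/\ell\ll1$, and
\[
\mathbb E\,Z_P(t')=\sum_{\ell\le P}\frac{2\gamma_{t'}\gamma_t-\gamma_{t'}^2}{2\ell}+O(1)=\tfrac12V_P(t)+O(1).
\]
By \eqref{eq:crit}, the right side of \eqref{eq:jensen} has expectation bounded below along our sequence of $P$.

Moreover, $\overline Z_P$ is a sum of independent, uniformly bounded random variables whose total variance tends to infinity. By the central limit theorem, for any fixed $K$ the probability that $M_P>K$ is at least $\frac12-o(1)$ along the sequence. Thus $\Sigma$ has probability at least $\frac12$. By Kolmogorov's zero--one law, it has probability $1$.
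\end{proof}

\subsection{Proof of Theorem \ref{thm:sep}}
By linearity we may assume that $\psi=1$ or $\mu(\psi)=0$. Decompose $\psi$ spectrally and apply Lemma \ref{lem:bias}. Then $\mathbb P_\psi$ is an integral of product measures with absolutely continuous factors. They all have the same bias $b$, where $b=\lambda^2$ in the first case and $b=0$ in the second.

Decompose each factor of $L^2(Y_0(r)^2)$ into the constants, the cuspidal isotypic spaces and the continuous spectrum. As $\Delta_r$ is bounded, we may assume that $\Phi$ lies in one of the resulting blocks. If $\psi=1$, we may assume that this block is not an exceptional pair. By Lemma \ref{lem:reduce}, it remains to show that $\mathbb P_\psi$ and $\mathbb Q_\Phi$ are mutually singular.

Suppose that one factor of the block consists of the constants. Then $\mathbb Q_\Phi$ is carried by the systems of eigenvalues occurring in $L^2(Y_0(r))$. Their projection to any two coordinates lies in the union of a countable set and a smooth curve. They therefore form a $\mathbb P_\psi$-null set.

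Otherwise, Lemma \ref{lem:bias} shows that $\mathbb Q_\Phi$ is an integral of measures of bias $\beta_t$, for one of the families \eqref{eq:families}, against an absolutely continuous measure in $t$. Lemma \ref{lem:sing} now applies. When $m=0$, its hypothesis holds by \eqref{eq:rs1} if $b=0$, and because the pair is not exceptional if $b=\lambda^2$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
Only exceptional pairs remain to be treated.

\begin{proposition}\label{prop:amp}
Let $\phi_1,\phi_2$ be real Maass cusp eigenforms on $Y$ that generate an exceptional pair $(\tau_1,\tau_2)$. Then $\Delta_1(1,\phi_1\otimes\phi_2)=0$.
\end{proposition}

\begin{proof}
Call this number $\Delta$, and put $v=\phi_1^-\phi_2^+\varphi$. The $K_p$-average of $|a_r\varphi\cdot\bar\varphi|$ is at most $\frac12(b_1+a_rb_1)$. By the tightness in Proposition \ref{prop:avg}, the convergence defining $J_r$ therefore extends to the functions $1\otimes\Phi$ with $\Phi$ continuous and vanishing at infinity. In particular,
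\[
\langle v,\varphi\rangle\to\Delta,\qquad
\langle a_rv,v\rangle\to J_r(1\otimes\phi_{1,r}\otimes\phi_{2,r}),\quad\text{where }\phi_{i,r}=\phi_i\cdot a_r\phi_i .
\]
For these bounded functions, the $L^2$ extension of $\Delta_r$ is still given by its defining formula, by dominated convergence.

Let $L$ be large but fixed. The implied constants below are independent of $L$. Take $r=\ell\ell'$, where $\ell,\ell'\in[L,2L]$ are distinct primes.

By \eqref{eq:rs2}, every exceptional pair $(\tau_1',\tau_2')$ satisfies $\tau_1'\boxtimes\tau_2'\cong\tau_1\boxtimes\tau_2$, and the latter is everywhere unramified. A cuspidal representation occurring on $Y_0(r)$ is unramified or special at each prime, and a special component makes the Rankin--Selberg product ramified. So the exceptional pairs occurring on $Y_0(r)$ consist of representations of level $1$. Let $\mathcal O$ be the orthogonal projection onto
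\[
\sum_{n\mid r}a_nL^2_{\mathrm{cusp}}(Y).
\]
Theorem \ref{thm:sep} now gives
\begin{equation}\label{eq:old}
|J_r(1\otimes\phi_{1,r}\otimes\phi_{2,r})|\le|\mu(\phi_{1,r})\mu(\phi_{2,r})|+C\|\mathcal O\phi_{1,r}\|\,\|\mathcal O\phi_{2,r}\| .
\end{equation}

To project $\phi_{i,r}$ onto $a_nL^2(Y)$, one averages $\phi_i$ over neighbours at the primes dividing $n$, and independently averages $a_r\phi_i$ over neighbours at the primes dividing $r/n$. The result is $s_{\lambda_{\tau_i}}(r)\,a_n(\phi_i^2)$, which has norm $O(r^{-1/2+\theta})$.

By \eqref{eq:KS}, unit vectors in two different spaces $a_nL^2_{\mathrm{cusp}}(Y)$ have inner product $O(L^{-1/2+\theta})$. Hence $\|\mathcal O\phi_{i,r}\|\ll r^{-1/2+\theta}$ for large $L$, and \eqref{eq:old} is $O(r^{-1+2\theta})$. It follows that
\begin{equation}\label{eq:off}
\lim|\langle T_\ell v,T_{\ell'}v\rangle|\ll r^{-1/2+2\theta}\ll L^{-1/2}.
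\end{equation}
The vector $v$ has bounded norm and weight $k\ne0$, so \eqref{eq:KS} also gives
\begin{equation}\label{eq:diag}
\|T_\ell v\|^2\ll L^{2\theta}.
\end{equation}

Since the pair is exceptional, \eqref{eq:rs1} implies that
\[
\sum_\ell\lambda(\ell)^4\ell^{-\sigma}\ge(1-o(1))\log\frac1{\sigma-1}\qquad\text{as }\sigma\to1^+ .
\]
So the primes with $|\lambda(\ell)|\ge\frac12$ have a divergent sum of reciprocals. For arbitrarily large $L$, the set $\mathcal L$ of such primes in $[L,2L]$ therefore has at least $L^{1/2}$ elements. Put
\[
A=\frac1{|\mathcal L|}\sum_{\ell\in\mathcal L}\sgn(\lambda(\ell))\,T_\ell .
\]
The eigenvalue of $A$ on $\varphi$ tends to a limit that is at least $\frac12$. By \eqref{eq:off} and \eqref{eq:diag},
\[
\tfrac14|\Delta|^2\le\lim|\langle Av,\varphi\rangle|^2\le\limsup\|Av\|^2\ll L^{2\theta-1/2}.
\]
Letting $L\to\infty$ gives $\Delta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
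Theorem \ref{thm:sep} and Proposition \ref{prop:amp} show that $\Delta_1=0$, that is, $J_1=\mu^{\otimes3}$. By \eqref{eq:weyl}, the images of $\nu_f$ converge vaguely to $\mu^{\otimes3}$ along our subsequence. The limit is a probability measure, so the convergence is weak.
\end{proof}

\end{document}
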